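\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\follow}{\mathcal{F}}
\newcommand{\CSP}{\mathrm{CSP}}

\title{Taylor Shifts, Short Periods and Periodic Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of periodic constraint satisfaction on $\Z^d$, for every finite constraint language and every fixed $d$. If the language has a weak near-unanimity polymorphism, the problem is solvable in polynomial time. Otherwise it is PSPACE-complete for $d = 1$ and undecidable for $d \geq 2$. We deduce the algorithm from a bound on periods: a nonempty subshift of finite type with alphabet $A^n$ and window $\{0,1\}^d$, closed under a fixed idempotent weak near-unanimity operation on $A$, has a point whose period is polynomial in $n$. The proof uses an effective form of Salo's representation of avoshifts by nondeterministic cellular automata. We also show that in group shifts, abelian or not, local validity with a polynomial margin implies global validity.
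\end{abstract}

\section{Introduction}

A subshift of finite type is the solution set of a periodic system of constraints, and in dimension two no algorithm can tell whether such a system has a solution. One may ask how hard the problem is when all constraints come from a fixed list of relations. For finite systems, this is answered by the dichotomy theorem of Bulatov and Zhuk. In this paper, we answer it for periodic systems in each fixed dimension.

Our starting point is an idea of Salo \cite{Sa25}. Suppose that the possible values of a cell, given the cells preceding it, can be read from a bounded window. Then the cells of a sufficiently slanted hyperplane can be filled independently of each other, so the subshift is generated by a nondeterministic cellular automaton. Fixing the choices of the automaton and inducting on dimension gives a periodic point. We apply this idea, with bounds, to certain factors of the solution set.

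The problem and earlier work are described in Section~\ref{sec:Motivation}, and the results in Section~\ref{sec:Results}. Section~\ref{sec:Examples} gives two examples of long periods.

\subsection{Motivation and background}
\label{sec:Motivation}

A \emph{constraint language} $\Gamma$ is a finite set of relations on a finite set $A$. The problem $\CSP(\Gamma)$ asks whether a given finite conjunction of these relations is satisfiable. An instance of the \emph{periodic} problem $\CSP_d(\Gamma)$ consists of a finite set $I$ of \emph{layers} and a finite list of constraints
\[ R((u_1,i_1), \ldots, (u_k,i_k)), \qquad R \in \Gamma,\ u_j \in \Z^d,\ i_j \in I, \]
with the offsets $u_j$ written in unary. A \emph{solution} is $x \in A^{\Z^d \times I}$ such that $(x_{v+u_1,i_1}, \ldots, x_{v+u_k,i_k}) \in R$ for each listed constraint and each $v \in \Z^d$. The problem asks whether a solution exists.

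A \emph{polymorphism} of $\Gamma$ is an operation on $A$ which, applied coordinatewise, preserves every relation of $\Gamma$. An operation $\omega$ of arity at least two is a \emph{weak near-unanimity operation}, or \emph{WNU}, if
\[ \omega(y,x,\ldots,x) = \omega(x,y,x,\ldots,x) = \cdots = \omega(x,\ldots,x,y). \]
Bulatov \cite{Bu17} and Zhuk \cite{Zh20} proved that $\CSP(\Gamma)$ is in P if $\Gamma$ has a WNU polymorphism. Otherwise it is NP-complete \cite{BuJeKr05,MaMc08}.

\begin{example}
The Ledrappier subshift is the solution set of an instance over the relation $x+y+z = 0$ on $\F_2$, which has the WNU polymorphism $x+y+z$. The golden mean shift is the solution set of an instance over the relation $\neg x \vee \neg y$, which has the WNU polymorphism $\min$. The language of $3$-SAT has no WNU polymorphism, and its periodic instances encode all sets of Wang tiles.
\end{example}

Orlin \cite{Or85} showed that periodic $3$-SAT is PSPACE-complete on $\Z$. Freedman \cite{Fr98a} proposed that problems in P should remain decidable in a suitable infinite limit. As a test case, he showed that on $\Z^2$ periodic $2$-SAT is decidable, while periodic $3$-SAT is not \cite{Fr98b}. Periodic problems for other Boolean languages were studied by Marathe, Hunt, Rosenkrantz and Stearns \cite{MaHuRoSt98}. Chen \cite{Ch05} studied the problem over arbitrary finite domains, and found two broad classes of languages where it is solvable in polynomial time. These works leave open the problem of identifying all such languages. A dichotomy for the much larger class of automatic instances is proved in \cite{CuMo26}.

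On the side of symbolic dynamics, the closest results concern group shifts and their generalizations. Group shifts have dense periodic points and decidable languages \cite{KiSc88}, and their traces are computable \cite{BeKa24}. Avoshifts have similar algorithmic properties \cite{Sa24}, and they have periodic points \cite{Sa25}. These results are qualitative. The existence of periodic points makes emptiness decidable, but it gives no useful bound on the running time.

\subsection{New results}
\label{sec:Results}

An operation $\omega$ is \emph{idempotent} if $\omega(x,\ldots,x) = x$. A point has \emph{period $N$} if it is fixed by all shifts in $N\Z^d$. We refer to the subshifts in the following theorem, which is our main result, as \emph{Taylor shifts}.

\begin{theorem}
\label{thm:Periods}
Let $\omega$ be an idempotent WNU on a finite set $A$, and let $d \geq 1$. There is a constant $C$ with the following property. If $X \subset (A^n)^{\Z^d}$ is a nonempty subshift of finite type with window $\{0,1\}^d$, and $X$ is closed under coordinatewise application of $\omega$, then $X$ has a point with period at most $(2n)^C$.
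\end{theorem}

The bound is polylogarithmic in the size of the alphabet. Already for $d = 1$, the pigeonhole principle gives only $|A|^n$. The theorem reduces a periodic instance to finite instances of polynomial size, and this gives the classification (see also Table~\ref{tab:Summary}).

\begin{theorem}
\label{thm:Dichotomy}
Let $\Gamma$ be a constraint language and let $d \geq 1$. If $\Gamma$ has a WNU polymorphism, then $\CSP_d(\Gamma)$ is in P. Otherwise it is PSPACE-complete for $d = 1$, and $\Pi^0_1$-complete for $d \geq 2$.
\end{theorem}

Thus on the plane, each of these problems is either in P or undecidable. If $\mathrm{P} \neq \mathrm{NP}$, then Freedman's proposal holds for constraint satisfaction in a strong form: the limit of a problem in P is again in P.

\begin{table}
\centering
\begin{tabular}{|l|l|l|}
\hline
 & WNU polymorphism & no WNU polymorphism \\
\hline
finite instances & P \cite{Bu17,Zh20} & NP-complete \cite{BuJeKr05,MaMc08} \\
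\hline
periodic, $d = 1$ & \textbf{P} & PSPACE-complete \\
\hline
periodic, $d \geq 2$ & \textbf{P} & $\Pi^0_1$-complete \\
\hline
least period & \textbf{polynomial} & need not exist if $d \geq 2$ \\
\hline
\end{tabular}
\caption{The classification, with our contributions in bold. The periodic entries of the last column follow from \cite{Or85,Be66} by gadget reductions.}
\label{tab:Summary}
\end{table}

One step of the proof is a statement about group shifts. For nonabelian groups, we are not aware of an earlier explicit bound of this kind.

\begin{theorem}
\label{thm:Margin}
Let $H$ be a finite group and let $d \geq 1$. There is a constant $C$ with the following property. Let $X \subset (H^n)^{\Z^d}$ be defined by a subgroup of allowed patterns of shape $\{0,1\}^d$. If a pattern on a box has a locally valid extension to the $(2n)^C$-neighborhood of the box, then it appears in $X$.
\end{theorem}

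To prove Theorem~\ref{thm:Periods}, we shrink the sets of values of the variables in a bounded number of rounds, each of which multiplies the period by a polynomial factor. By a theorem of Zhuk \cite{Zh21}, a set of values has either an affine quotient or a family of strong subuniverses.

In the affine case, $X$ has an affine factor $Y$, and we need a short period in $Y$. We show that the linear part of $Y$ is an image of a group defined by local constraints, although this group is shift-invariant only up to renaming the symbols in each cell. A counting argument bounds the follower windows of such groups, and we can then run Salo's construction at polynomial cost. In the other case, we show that conflicts between strong subuniverses travel along paths, and so are controlled by a lattice with short generators.

The plan of Section~\ref{sec:Affine} is that of \cite{Sa25}, but we prove the case we need from scratch in order to get bounds. The counting in Sections~\ref{sec:Down} and~\ref{sec:Twisted} is modeled on Dub\'e's degree bound for Gr\"obner bases \cite{Du90}, and our maximal flats are the standard pairs of \cite{StTrVo95}. Lemma~\ref{lem:TwoValued} is a minimal set argument of Hobby and McKenzie \cite{HoMc88}. Propagating an extremal absorbing set is an idea of Barto and Kozik \cite{BaKo14}.

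\subsection{Two examples of long periods}
\label{sec:Examples}

\begin{example}
\label{ex:Lower}
Let $k$ be a power of two, and consider the binary configurations satisfying
\[ y_{v + k\vec e_i} = y_{v + \vec e_{i+1}} \quad (1 \leq i < d), \qquad y_{v + k \vec e_d} \neq y_v. \]
These are the configurations $y_v = \psi(v_1 + kv_2 + \cdots + k^{d-1}v_d)$ with $\psi(t + k^d) \neq \psi(t)$ for all $t$. Every period is a multiple of $2k^d$. By adding $O(k)$ layers holding shifted copies of $y$, we can make the window $\{0,1\}^d$. The resulting subshift is closed under majority, so the exponent in Theorem~\ref{thm:Periods} must in general be at least $d$.
\end{example}

\begin{example}
Let $Y_k \subset \F_2^{\Z^2}$ consist of the vertically constant configurations with $y_{v + 2^k \vec e_1} = y_v + 1$. By the simulation theorem of \cite{DuRoSh12}, $Y_k$ is a factor of a subshift of finite type that can be computed from any program printing $k$. So the least period of an affine factor is not bounded by any computable function of the size of the cover. This is why the affine case must use the algebraic structure of all layers of $X$, including those that the factor does not see.
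\end{example}

\section{Definitions and basic facts}

\subsection{Numbers}

We have $0 \in \N$, and $\subset$ allows equality. Distances in $\Z^d$ are in the supremum norm. For $a, b \in \Z^d$, the \emph{box} $[a,b]$ is $\prod_j [a_j,b_j]$. We write $\vec 1 = (1,\ldots,1)$, and $|a|$ for the sum of the coordinates of $a \in \N^r$. A quantity is \emph{polynomial} in $n$ if it is at most $(2n)^C$, where $C$ depends only on data declared to be fixed. The dimension is always fixed.

\subsection{Symbolic dynamics}

Given a finite set $I$ of layers, a \emph{variable} is an element $\xi = (v,i)$ of $V = \Z^d \times I$. Its \emph{site} is $v$, and $\xi + u = (v+u,i)$. The shifts act by $\sigma_u(x)_\xi = x_{\xi+u}$, and a \emph{subshift} is a closed shift-invariant subset of $A^V$. For $\Lambda \subset \Z^d$, we write $x|\Lambda$ for the restriction to $\Lambda \times I$. For a set $U$ of configurations, $U_\xi = \{x_\xi \;|\; x \in U\}$. The \emph{domain} of layer $i$ in a subshift $X$ is $X_{(0,i)}$.

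Let $W = \{0,1\}^d$. A set $X$ of configurations is \emph{one-step} if it contains every $x$ such that $x|(v+W) \in X|(v+W)$ for all $v$. The \emph{$L$-grouping} of $x$ has layers $[0,L-1]^d \times I$, and its value at $(v,(r,i))$ is $x_{Lv+r,i}$. A set defined by constraints of diameter at most $L$ has a one-step $L$-grouping. If the $L$-grouping of $x$ has period $N$, then $x$ has period $LN$.

A total order $\prec$ on $V$ is \emph{invariant} if $\xi \prec \eta$ implies $\xi + u \prec \eta + u$.

\subsection{Algebras}

An \emph{algebra} $\bB$ is a finite set $B$ with a family of idempotent operations. Its \emph{term operations} are the compositions of these operations and projections. Its \emph{polynomial operations} are obtained from term operations by fixing some arguments. The algebra is \emph{Taylor} if it has a WNU term operation. A \emph{subuniverse} is a subset closed under the operations; a nonempty subuniverse of a Taylor algebra is again a Taylor algebra. A subuniverse $R$ of $\bB^k$ is \emph{subdirect} if it projects onto $B$ in every coordinate. For $k = 2$ and $E \subset B$, put $R(E) = \{y \;|\; \exists x \in E : (x,y) \in R\}$.

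For a ternary term operation $t$, a subuniverse $E$ is \emph{$t$-absorbing} if $t(x,y,z) \in E$ whenever at least two of the arguments are in $E$. An \emph{affine quotient} of $\bB$ is a surjection $\lambda : B \to \F_p^r$, with $p$ prime and $r \geq 1$, whose fibers are subuniverses, and for which some term operation $t$ satisfies
\[ \lambda(t(x,y,z)) = \lambda(x) - \lambda(y) + \lambda(z). \]

\begin{theorem}[Zhuk]
\label{thm:Zhuk}
A Taylor algebra $\bB$ with at least two elements satisfies one of the following.
\begin{itemize}
\item[(a)] It has an affine quotient.
\item[(b)] It has a nonempty proper $t$-absorbing subuniverse for some $t$.
\item[(c)] It has a homomorphism $\chi$ onto an algebra $\bS$ with $|S| \geq 2$, such that: every operation on $S$ is a polynomial operation; for subdirect $R \subset S^2$, each $R(\{s\})$ is a singleton or $S$; and a subdirect $R \subset S^k$ contains every tuple that agrees with some element of $R$ on each pair of coordinates.
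\end{itemize}
\end{theorem}

This is \cite[Theorem~3.3]{Zh21}, in the following reading. Binary absorbing and central subuniverses are ternary absorbing \cite[Section~3.2]{Zh21}, and in a Taylor algebra nontrivial projective subuniverses are binary absorbing \cite[Lemma~3.4]{Zh21}. These cases give (b), and a $p$-affine quotient gives (a). The remaining case gives a polynomially complete quotient $\bS$ with no nontrivial subuniverses of these three kinds. Its PC subuniverses are $\emptyset$, $S$ and the singletons, so the properties of $R$ in (c) follow from parts (2) and (3) of \cite[Theorem~3.5]{Zh21}.

We will treat (b) and (c) together.

\begin{definition}
A \emph{strong family} of $\bB$ is a nonempty family $\cB$ of nonempty proper subuniverses with the following properties.
\begin{itemize}
\item[(S1)] If $R \subset B^2$ is subdirect, $E, E' \in \cB$ and $R(E) \cap E' = \emptyset$, then $R(E)$ is contained in a member of $\cB$.
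\item[(S2)] If $R \subset B^k$ is subdirect, $E_1, \ldots, E_k \in \cB$, and for all $i, j$ some $x \in R$ has $x_i \in E_i$ and $x_j \in E_j$, then $R$ meets $E_1 \times \cdots \times E_k$.
\item[(S3)] For disjoint $E_0, E_1 \in \cB$, there are binary polynomial operations $\wedge, \vee$ with $E_i \wedge E_j \subset E_{\min(i,j)}$ and $E_i \vee E_j \subset E_{\max(i,j)}$ for $i,j \in \{0,1\}$.
\end{itemize}
\end{definition}

\begin{lemma}
\label{lem:TwoCases}
A Taylor algebra with at least two elements has an affine quotient or a strong family.
\end{lemma}

\begin{proof}
In case (b), let $\cB$ consist of all nonempty proper $t$-absorbing subuniverses, for the given $t$. In (S1), subdirectness shows that $R(E)$ is nonempty and $t$-absorbing. It misses $E'$, so it is in $\cB$. For (S2), induct on $k$. If $k \geq 3$, there are $x^1, x^2, x^3 \in R$ such that $x^i$ satisfies all requirements except possibly the $i$th, and then $t(x^1,x^2,x^3)$ satisfies all of them. For (S3), use $t(x,y,a_0)$ and $t(x,y,a_1)$ with $a_i \in E_i$.

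In case (c), let $\cB$ consist of the fibers of $\chi$. Then (S1) and (S2) follow by applying $\chi$ to $R$, and (S3) by lifting polynomial operations from $\bS$.
\end{proof}

\section{Some geometry of down sets}
\label{sec:Down}

A set $\Delta \subset \N^r$ is \emph{down} if it is closed under decreasing coordinates. A function on $\N^r$ is \emph{$D$-determined} if its value at $x$ depends only on $(\min(x_1,D), \ldots, \min(x_r,D))$, and a set is $D$-determined if its characteristic function is. Put $h_\Delta(z) = \sum_{x \in \Delta} z^{|x|}$. By Dickson's lemma, every down set is $D$-determined for some $D$, and so $h_\Delta$ is rational. The following lemma bounds $D$.

\begin{lemma}
\label{lem:Down}
Fix $r, c \geq 1$. Let $\Delta_1, \ldots, \Delta_m \subset \N^r$ be down sets, and suppose
\begin{equation}
\label{eq:Series}
\sum_{s=1}^m \alpha_s z^{\epsilon_s} h_{\Delta_s}(z) = \gamma (1-z)^{-r}
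\end{equation}
with $\alpha_s \in [1/c, 1]$, $\epsilon_s \in \{0, \ldots, r\}$ and $\gamma$ real. Then all $\Delta_s$ are $D$-determined for some $D$ polynomial in $m$.
\end{lemma}

\begin{proof}
A \emph{$j$-flat} is a subset of $\N^r$ obtained by fixing the values of $r-j$ coordinates and leaving the rest free. Each $\Delta_s$ is the union of the maximal flats it contains. There are finitely many of these: in a $D$-determined down set, a coordinate fixed to a value at least $D$ can be freed.

By downward induction on $j$, we find a polynomial $D_j$ such that all fixed values of all maximal flats of dimension at least $j$ are less than $D_j$. Then $D = D_0$ works. Take $D_r = 1$. Let $j < r$ and write $D' = D_{j+1}$.

\textbf{Counting the maximal $j$-flats.} Let $k_s$ be their number in $\Delta_s$, and let $\Delta_s'$ be the union of the maximal flats of higher dimension. A maximal $j$-flat meets any other maximal flat in a flat of dimension less than $j$, or not at all. Therefore
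\[ \lim_{z \to 1} (1-z)^j \bigl(h_{\Delta_s}(z) - h_{\Delta'_s}(z)\bigr) = k_s. \]
Since $\Delta'_s$ is $D'$-determined, $z^{\epsilon_s} h_{\Delta'_s}(z)$ is a sum of at most $(D'+1)^r$ terms $z^a (1-z)^{-\ell}$ with $a \leq rD' + r$ and $\ell \leq r$. In the expansion of such a term in powers of $1-z$, the coefficient of $(1-z)^{-j}$ is $0$ or $\pm\binom{a}{\ell-j}$. On the right side of \eqref{eq:Series} this coefficient is zero. Hence
\[ \sum_s k_s \leq k := c\, m\, (D'+1)^r (rD'+r)^r. \]

\textbf{Bounding their fixed values.} Suppose a maximal $j$-flat of $\Delta_s$ fixes some coordinate to $t \geq D'$. Changing this value to any $t' \in [D',t]$ gives a flat in $\Delta_s$, and this flat is again maximal. Indeed, a maximal flat of higher dimension containing it would have to leave this coordinate free, and would then contain the original flat. So $t - D' + 1 \leq k$, and we can take $D_j = D' + k$.
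\end{proof}

\section{An effective theory of twisted group shifts}
\label{sec:Twisted}

\subsection{Constraints and followers}

In this section and the next, an integer $c \geq 2$ is fixed.

\begin{definition}
A \emph{twisted group shift} with layers $I$ is given by groups $G_\xi$ of order at most $c$ for $\xi \in V$, and subgroups $K_v \leq \prod_{\xi \in (v+W) \times I} G_\xi$ for $v \in \Z^d$. We require that for each $u \in \Z^d$ there are isomorphisms $\theta_\xi : G_{\xi+u} \to G_\xi$ which, applied coordinatewise, map $K_{v+u}$ onto $K_v$ for all $v$.
\end{definition}

For $\Lambda \subset \Z^d$, let $G(\Lambda)$ be the group of \emph{locally valid} patterns, meaning the $g \in \prod_{\xi \in \Lambda \times I} G_\xi$ with $g|(v+W) \in K_v$ whenever $v + W \subset \Lambda$. Write $G = G(\Z^d)$. No compatibility is required between the isomorphisms for different $u$. Their purpose is to make all the orders and indices below invariant under translation.

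Given an invariant order $\prec$, a layer $i$ and $a, b \in \N^d$, define the \emph{follower group}
\[ \follow_i(a,b) = \{ g_{0,i} \;|\; g \in G([-a,b]),\ g_\eta = 1 \mbox{ for all } \eta \prec (0,i) \mbox{ in the box} \}. \]
By restriction, this group can only shrink when $(a,b) \in \N^{2d}$ grows.

\subsection{A theorem about followers}

The next theorem is a quantitative analog of the avo property of \cite{Sa24,Sa25}.

\begin{theorem}
\label{thm:Followers}
For a twisted group shift with $n$ layers, there is $D \geq 1$ polynomial in $n$ such that each $\follow_i$ is $D$-determined, for every invariant order.
\end{theorem}

\begin{proof}
We compute the order of $G([0,k])$, for $k \in \N^d$, in two ways.

\textbf{Adding variables.} Let $f_i = |\follow_i|$. This is a nonincreasing function from $\N^{2d}$ to $\{1, \ldots, c\}$. Setting the variables of the box to $1$ one at a time, in the order $\prec$, gives a chain of subgroups whose quotients are isomorphic to follower groups. Thus
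\begin{equation}
\label{eq:Variables}
\log |G([0,k])| = \sum_{i} \sum_{a+b=k} \log f_i(a,b).
\end{equation}

\textbf{Adding constraints.} Enumerate $W \times I$, and enumerate each $(v+W) \times I$ by translation. For $0 \leq s \leq n2^d$, let $K_{v,s}$ be the group of patterns on $v + W$ that agree with some element of $K_v$ on the first $s$ variables. These groups decrease from the full product to $K_v$, and $[K_{v,s-1} : K_{v,s}] \leq c$. Order the constraints $K_{v,s}$ with $s \geq 1$ lexicographically by $v$, and then by $s$.

Let $P = P_s(a,b)$ be the group of patterns on $[-a, b + \vec 1]$ which satisfy all constraints that precede $K_{0,s}$ and have $v \in [-a,b]$. Let $g_s(a,b)$ be the index in $P$ of the subgroup that also satisfies $K_{0,s}$. Recall that for subgroups $P' \leq P$ and $K$ of any finite group,
\[ [P' : P' \cap K] \leq [P : P \cap K]. \]
Since $P$ satisfies $K_{0,s-1}$, this gives $g_s \leq c$. If $(a',b') \geq (a,b)$, then $P_s(a',b')$ restricts onto a subgroup $P'$ of $P$, and $g_s(a',b')$ can be computed in $P'$. So $g_s$ is nonincreasing. Imposing the constraints of $[0,k]$ one at a time gives
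\begin{equation}
\label{eq:Constraints}
\log |G([0,k])| = \gamma \prod_{j=1}^d (k_j+1) - \sum_{s} \sum_{a+b = k - \vec 1} \log g_s(a,b),
\end{equation}
where $\gamma = \sum_i \log |G_{0,i}|$.

\textbf{Comparing.} Equate \eqref{eq:Variables} and \eqref{eq:Constraints}, multiply by $z^{|k|}$ and sum over $k$:
\[ \sum_i \sum_{x \in \N^{2d}} z^{|x|} \log f_i(x) + z^d \sum_s \sum_{x \in \N^{2d}} z^{|x|} \log g_s(x) = \gamma (1-z)^{-2d}. \]
If $f$ is one of the $f_i$ or $g_s$, then $\log f$ is the sum over $t = 2, \ldots, c$ of the characteristic functions of the down sets $\{f \geq t\}$, with weights $\log\frac{t}{t-1} \in [1/c,1]$. There are at most $cn(1+2^d)$ such sets in all. By Lemma~\ref{lem:Down}, the $f_i$ are $D$-determined, with a polynomial bound on $D$ that does not depend on the order. Nested finite groups of equal order are equal, so the $\follow_i$ are $D$-determined as well.
\end{proof}

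The following lemma contains Theorem~\ref{thm:Margin} as the untwisted case.

\begin{lemma}
\label{lem:Margin}
With $D$ as above, $G|\Lambda = G(\Lambda + [-D,D]^d)|\Lambda$ for every box $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be a box, and obtain $\Lambda''$ by moving one of its faces outward. Let $\Lambda^-$ be the part of $\Lambda'$ at distance at least $D$ from that face. Choose an invariant order that first compares sites in the direction of the move. Then $\Lambda^- \times I$ is an initial segment of the variables of both boxes. The orders of $G(\Lambda'')|\Lambda^-$ and $G(\Lambda')|\Lambda^-$ are therefore products of orders of follower groups over this segment, and they agree by Theorem~\ref{thm:Followers}. The first group is contained in the second, so they are equal.

Starting from $\Lambda + [-D,D]^d$, apply this to each of the $2d$ faces in turn. This extends the pattern on $\Lambda$ to locally valid patterns on arbitrarily large boxes, and we conclude by compactness. The other inclusion is trivial.
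\end{proof}

\section{Affine shifts as nondeterministic spacetimes}
\label{sec:Affine}

An \emph{affine shift} is a subshift $Y \subset \F_p^{\Z^d \times J}$ which is a coset of a linear subshift $Y_0$. A twisted group shift $G$ \emph{covers} $Y$ if $J \subset I$, we have $G_\xi = \F_p$ on the layers of $J$, and the projection of $G$ to these layers is $Y_0$.

\subsection{Independent choices}

Suppose $Y$ is covered by $G$, and let $D$ be given by Theorem~\ref{thm:Followers}. Order $\Z^d \times J$ by comparing $v_d, v_{d-1}, \ldots, v_1$ and then the layer, and call this order $\prec_0$. A layer $j \in J$ is \emph{free} if some $y \in Y_0$ vanishes before $(0,j)$ but not at $(0,j)$. Otherwise it is \emph{determined}. We use the same words for the variables of the layer. Put
\[ \vec w = (1, D+1, \ldots, (D+1)^{d-1}), \]
and call $\vec w \cdot v$ the \emph{level} of a variable with site $v$.

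\begin{lemma}
\label{lem:Choices}
On $Y$, each determined variable is given by a translation-invariant affine rule, which reads only earlier layers at the same site and finitely many variables on the $(D+1)^d$ preceding levels. For each $y \in Y$ and each assignment to the free variables of nonnegative level, exactly one point of $Y$ extends this assignment and agrees with $y$ on negative levels.
\end{lemma}

\begin{proof}
\textbf{The rules.} Extend $\prec_0$ to an invariant order on $V$ in which the variables of $\Z^d \times J$ precede all others. If $\follow_j(D\vec 1, D\vec 1)$ is nontrivial, then so is $\follow_j(t\vec 1, t\vec 1)$ for all $t$, and $j$ is free by compactness. So for determined $j$, a point of $Y_0$ that vanishes on the variables preceding $(0,j)$ in $[-D,D]^d$ also vanishes at $(0,j)$. Hence $y_{0,j}$ is a linear function of these variables on $Y_0$, and an affine function of them on $Y$. For nonzero $u \in [-D,D]^d$, the number $\vec w \cdot u$ has the sign of the last nonzero coordinate of $u$, and absolute value less than $(D+1)^d$. This gives the first claim. Uniqueness in the second claim follows by induction on level and layer.

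\textbf{Existence.} Let $\Phi$ be the set of free variables of nonnegative level, and let $Y_0^-$ be the restriction of $Y_0$ to negative levels. We must show that restriction maps $Y_0$ onto $Y_0^- \times \F_p^\Phi$. If it does not, then by compactness $Y_0$ satisfies a finite linear relation among variables of negative level and variables of $\Phi$, in which at least one of the latter occurs.

Let $\prec_1$ compare levels first and break ties by $\prec_0$. The $\prec_1$-last variable of the relation lies in a free layer. On $Y_0$, every variable of this layer or of a determined layer is then a function of $\prec_1$-earlier variables within bounded distance. If there are $\phi$ free layers, we get
\[ \dim Y_0|[1,t]^d \leq (\phi - 1)t^d + O(t^{d-1}). \]
But the shifts of the points witnessing freeness are in echelon form with respect to $\prec_0$, so this dimension is at least $\phi t^d$. This is a contradiction for large $t$.
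\end{proof}

\subsection{Rotating and grouping}

After a change of basis and a grouping, Lemma~\ref{lem:Choices} lets us produce each slice of a point from the previous slice by local choices. As in \cite{Sa25}, we now fix the choices. The pigeonhole principle would cost an exponential in each dimension, so we take care to keep the resulting automaton affine.

\begin{lemma}
\label{lem:Fitting}
Let $f$ be an affine self-map of an $m$-dimensional affine space $P$ over $\F_p$. If $N > m$ is a power of $p$, then $f^N$ has a fixed point.
\end{lemma}

\begin{proof}
Realize $P$ as $\{\ell = 1\}$ for a linear functional $\ell$ on $\F_p^{m+1}$, and extend $f$ linearly, so that $\ell \circ f = \ell$. By Fitting's lemma, the space is the direct sum of the kernel and the image of $(f-1)^N = f^N - 1$. Since $\ell$ vanishes on the image, the kernel meets $P$.
\end{proof}

\begin{theorem}
\label{thm:Affine}
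An affine shift over $\F_p$ which is covered by a twisted group shift with $n$ layers has a point whose period is a power of $p$ and polynomial in $n$.
\end{theorem}

\begin{proof}
We induct on $d$, the case $d = 0$ being trivial. With notation as above, the map $Mv = (v_2, \ldots, v_d, \vec w \cdot v)$ is in $\mathrm{GL}(d,\Z)$. Let $L$ be the least power of $p$ with $L \geq (D+1)^d$. Move each site $v$ to $Mv$, and take the $L$-grouping. Since $MW$ has diameter at most $L$, this gives an affine shift $Y'$ covered by a twisted group shift $G'$ with $nL^d$ layers. The constraint of $G'$ on a window is the conjunction of the old constraints inside it.

The \emph{$k$th slice} of a point is its restriction to $\Z^{d-1} \times \{k\}$. Let $Z$ be the set of slices of points of $Y'$, which is an affine shift of dimension $d-1$. Let $D'$ be the constant of Theorem~\ref{thm:Followers} for $G'$. The group $G'(\Z^{d-1} \times [-D',D'])$ is a twisted group shift of dimension $d-1$ with $nL^d(2D'+1)$ layers. By Lemma~\ref{lem:Margin} and compactness it has the same middle slices as $G'$, so it covers $Z$. By induction, $Z$ has a point whose period $N_1$ is a power of $p$ and polynomial in $n$.

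Given $z \in Z$, take a point of $Y'$ with $z$ as slice $-1$, and apply Lemma~\ref{lem:Choices} with all free variables of nonnegative level set to zero. A slice consists of $L$ levels, so the rules compute each new slice from the previous slice alone. Thus there is an affine map $f : Z \to Z$ commuting with the shifts, such that for every $z \in Z$ the slices $z, f(z), f^2(z), \ldots$ appear consecutively in a point of $Y'$.

The points of $Z$ with period $N_1$ form a nonempty $f$-invariant affine space, of dimension at most $m = nL^dN_1^{d-1}$. Let $N_2$ be the least power of $p$ exceeding $m$. By Lemma~\ref{lem:Fitting}, this space contains $z$ with $f^{N_2}(z) = z$. The configuration whose $k$th slice is $f^{k \bmod N_2}(z)$ has period $\max(N_1,N_2)$. It agrees with a point of $Y'$ on a halfspace, so by periodicity it lies in $Y'$. Since $M$ preserves every lattice $N\Z^d$, the corresponding point of $Y$ has period $L\max(N_1,N_2)$.
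\end{proof}

\section{Taylor shifts and their reductions}

Fix a Taylor algebra $\bA$ with $q$ elements. An \emph{$\bA$-shift} is a nonempty one-step subshift of $A^V$ that is closed under the operations of $\bA$, applied coordinatewise. Its domains are subuniverses. Throughout this section, $X$ is an $\bA$-shift with $n$ layers.

\begin{definition}
We say a set $B \subset A$ can be \emph{eliminated} from $X$ with period $N$ if there is an $N\Z^d$-invariant set $X' \subset X$ whose $N$-grouping is an $\bA$-shift in which no layer has domain $B$.
\end{definition}

Our sets $X'$ are obtained by restricting individual variables to subuniverses, in an $N\Z^d$-invariant way. The $N$-grouping of such a set is an $\bA$-shift as soon as it is nonempty.

\subsection{Affine quotients}

We use the standard fact that a nonempty compact topological semigroup $\cS$ has an idempotent $e$ such that $e\cS e$ is a group. Any idempotent of the minimal ideal will do \cite[Chapters~1--2]{HiSt98}.

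\begin{lemma}
\label{lem:EliminateAffine}
A domain $B$ with an affine quotient can be eliminated with period polynomial in $n$.
\end{lemma}

\begin{proof}
Let $\lambda : B \to \F_p^r$ be the quotient, and let $t$ be a term operation of $\bA$ whose restriction to $B$ is as in the definition. Let $V_B$ be the set of variables in layers with domain $B$. Write $\lambda(x) = (\lambda(x_\xi))_{\xi \in V_B}$ and $Y = \lambda(X)$. This subshift is closed under $x - y + z$, so it is an affine shift with $Y_0 = Y - Y$.

We will cover $Y$ by a twisted group shift with at most $(q+1)n$ layers and $c = q!$. Then Theorem~\ref{thm:Affine} gives $y \in Y$ with polynomial period, and $X' = \{x \in X \;|\; \lambda(x) = y\}$ is as required.

\textbf{A semigroup.} Let $\cS$ consist of the families $s$ of maps $s_\xi : X_\xi \to X_\xi$ such that
\begin{itemize}
\item $s$, applied coordinatewise, maps $X$ into $X$; and
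\item for each $\xi \in V_B$, we have $\lambda \circ s_\xi = \lambda + \tau(s)_\xi$ for some $\tau(s)_\xi \in \F_p^r$.
\end{itemize}
This is a compact shift-invariant semigroup under composition, and $\tau$ is a homomorphism. Since $X$ is one-step, the first condition just says that $s$ preserves each $X|(v+W)$. So $\cS$ is one-step.

For $s \in \cS$ and $x \in X$ we have $\tau(s) = \lambda(s(x)) - \lambda(x) \in Y_0$. Conversely, for $x', x'' \in X$ the map $x \mapsto t(x,x',x'')$ is in $\cS$, and $\tau$ sends it to $\lambda(x'') - \lambda(x')$. Thus $\tau(\cS) = Y_0$.

\textbf{A group.} Let $e$ be an idempotent such that $G = e\cS e$ is a group. Then $\tau(e) = 0$, so $\tau(G) = Y_0$. Since $G = \{s \in \cS \;|\; s = ese\}$, it is one-step, and we take $K_v = G|(v+W)$. Each projection $G_\xi$ is a group acting faithfully on the image of $e_\xi$, so $|G_\xi| \leq q!$.

\textbf{Twisted invariance.} The idempotent $e$ need not be periodic. However, for $u \in \Z^d$ and $e' = \sigma_u(e)$, the set $e'\cS e' = \sigma_u(G)$ is also a group. Put
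\[ a = e'e, \qquad b = (ee'e)^{-1}ee', \]
with the inverse taken in $G$. Then $ba = e$. It follows that $ab$ is an idempotent of $e'\cS e'$, so $ab = e'$. Therefore $s \mapsto bsa$ is an isomorphism from $\sigma_u(G)$ to $G$, with inverse $s \mapsto asb$. Both maps act coordinatewise, so they give isomorphisms $\theta_\xi : G_{\xi+u} \to G_\xi$ that carry $K_{v+u}$ onto $K_v$.

Finally, $\tau(a) + \tau(b) = 0$, so these isomorphisms preserve $\tau$. Since $\tau(s)_\xi$ depends only on $s_\xi$, we can record $\tau(s)$ on at most $rn \leq qn$ additional layers with group $\F_p$. This gives the desired cover.
\end{proof}

\subsection{Strong families}

An operation on a set of tuples is \emph{coordinatewise} if each coordinate of the result depends only on the same coordinate of the arguments. The dependence may vary from one coordinate to another. The next lemma is essentially from \cite[Chapter~4]{HoMc88}.

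\begin{lemma}
\label{lem:TwoValued}
Let $P$ be a finite set of tuples and let $\phi : P \to \{0,1\}$ be onto. Suppose $P$ has coordinatewise binary operations $\wedge, \vee$ which $\phi$ takes to $\min, \max$. Then there are $a, b \in P$ with $\phi(a) = 0$ and $\phi(b) = 1$, which agree at every coordinate where some tuple with $\phi = 0$ agrees with some tuple with $\phi = 1$.
\end{lemma}

\begin{proof}
Among coordinatewise maps $e : P \to P$ with $\phi \circ e = \phi$, take one whose image $U$ is smallest. By minimality, every coordinatewise map $U \to U$ preserving $\phi$ is a bijection. Let $U^i = U \cap \phi^{-1}(i)$.

For $x, y \in U$, let $f(x,y)$ be the result of applying the map $x' \mapsto e(x' \wedge y)$ to $x$ exactly $|U|!$ times. Then $f$ is coordinatewise, and $\phi$ takes it to $\min$. If $y \in U^1$, the iterated map is a permutation of $U$, so $f(x,y) = x$. Now fix $b \in U^1$. The map $y \mapsto f(b,y)$ preserves $\phi$, so it is a bijection, and it is constant on $U^1$. Hence $U^1 = \{b\}$. Dually, $U^0 = \{a\}$ for some $a$. If $\phi(x) = 0$ and $\phi(y) = 1$, then $a = e(x)$ and $b = e(y)$ agree wherever $x$ and $y$ do.
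\end{proof}

Choose an invariant probability measure $\mu$ on $X$ whose support $X^*$ contains the support of every invariant measure; a suitable countable convex combination has this property. The set $X^*$ is closed under the operations of $\bA$, because the image of $\mu^{\otimes k}$ under a $k$-ary operation is invariant. We say $X$ is \emph{reduced} if $X$ and $X^*$ have the same domains. Put
\[ m = n2^q, \qquad Q = (2^q)!, \qquad k = \lceil \log_2 (d!\,(2m)^d) \rceil, \qquad N = Q^k. \]
Then $N$ is polynomial in $n$.

\begin{lemma}
\label{lem:Recurrence}
Suppose $X$ is reduced, and the domain $B$ of layer $i$ has a strong family $\cB$. Let $\xi = (0,i)$. Then there is $E \in \cB$ such that for every $u \in N\Z^d$, some $x \in X$ has $x_\xi \in E$ and $x_{\xi+u} \in E$.
\end{lemma}

\begin{proof}
Write $[\eta : E] = \{x \in X^* \;|\; x_\eta \in E\}$, and choose $E \in \cB$ maximizing $\mu[\xi : E]$. For $\eta$ in layer $i$, say a set is \emph{heavy at $\eta$} if it equals $[\eta : E']$ for some $E' \in \cB$ and has this maximal measure. Say $U \subset X^*$ is \emph{readable} at a variable $\zeta$, of any layer, if $U = [\zeta : U_\zeta]$. Since $\mu$ is invariant and has full support in $X^*$, we have the following principle:
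\begin{itemize}
\item[($*$)] if a heavy set is contained in $[\eta : E']$, where $\eta$ is in layer $i$ and $E' \in \cB$, then it equals $[\eta : E']$.
\end{itemize}

\textbf{Disjoint heavy sets.} Let $U$ and $U'$ be disjoint, and heavy at $\eta$ and $\eta'$ respectively. The relation $R = \{(x_\eta, x_{\eta'}) \;|\; x \in X^*\}$ is subdirect in $B^2$, and $U_{\eta'} = R(U_\eta)$ misses $U'_{\eta'}$. By (S1) and ($*$), the set $U$ is heavy at $\eta'$. Symmetrically, $U'$ is heavy at $\eta$.

We claim that for every variable $\zeta$,
\begin{equation}
\label{eq:Readable}
U \mbox{ is readable at } \zeta \iff U_\zeta \cap U'_\zeta = \emptyset \iff U' \mbox{ is readable at } \zeta.
\end{equation}
Readability of either set clearly implies the middle condition. Conversely, assume the middle condition, so that $\hat U = [\zeta : U_\zeta]$ contains $U$ and misses $U'$. We have $\hat U_\eta = R'(U_\eta)$ for the subdirect relation
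\[ R' = \{(x_\eta, y_\eta) \;|\; x, y \in X^*,\ x_\zeta = y_\zeta\}. \]
Since $U'$ is heavy at $\eta$, the set $\hat U_\eta$ misses $U'_\eta \in \cB$. By (S1) and ($*$), we get $\hat U = U$. The same argument applies to $U'$.

From now on, let $U^h = [\xi + h : E]$ for $h \in \Z^d$, and $U = U^0$. Suppose for contradiction that $u \in N\Z^d$ and no $x \in X$ has $x_\xi, x_{\xi+u} \in E$. Then $U$ and $U^u$ are disjoint heavy sets. Let $T$ be the set of variables at which $U$ is readable. The corresponding set for $U^h$ is $T + h$, so $T + u = T$ by \eqref{eq:Readable}. Call two variables \emph{adjacent} if their sites are at distance at most $1$, and let $T_0$ be the connected component of $\xi$ in $T$.

\textbf{The conflict travels along a path.} We show that $\xi + u \in T_0$. Both $U$ and $U^u$ are heavy at $\xi$, so (S3) applies to $U_\xi$ and $U^u_\xi$. Replace each constant in the resulting polynomial operations by a point of $X^*$ having that value at $\xi$. This gives coordinatewise operations on $U \cup U^u$, which act as $\min$ and $\max$ when we label $U$ by $0$ and $U^u$ by $1$. Apply Lemma~\ref{lem:TwoValued} to the restrictions of $U \cup U^u$ to finite sets of variables containing $\xi$. By \eqref{eq:Readable} and compactness, we obtain $a \in U$ and $b \in U^u$ that agree outside $T$.

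Let $x$ equal $a$ on $T_0$ and $b$ elsewhere. The variables of a window are pairwise adjacent. So $x$ agrees with $a$ on every window that meets $T_0$, and with $b$ on every other window. Thus $x \in X$. If $\xi + u \notin T_0$, then $x_\xi, x_{\xi+u} \in E$, contrary to our assumption. Hence $\xi + u \in T_0$, and $T_0 + u = T_0$.

\textbf{A lattice with short generators.} Consider the subgroup
\[ H = \{h \in \Z^d \;|\; U^h = U,\ T_0 + h = T_0\}. \]
We have $u \notin H$. The sets $U^{ju}$ are all readable at $\xi$, so there are at most $2^q$ of them. Therefore $Qu \in H$.

The \emph{type} of $\zeta \in T_0$ consists of its layer and the set $U_\zeta$. If $\zeta, \zeta + h \in T_0$ have the same type, then $U^h = [\zeta + h : U_\zeta] = U$. It follows that $T + h = T$, then that $T_0 + h = T_0$, and so $h \in H$. Thus $H$ has at most $m$ orbits on the connected graph $T_0$, and every element of $T_0$ is within $m-1$ steps of $\xi + H$.

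Given $h \in H$, follow a path in $T_0$ from $\xi$ to $\xi + h$, and pick a nearest element of $\xi + H$ at each step. This writes $h$ as a sum of elements of $H$ of norm less than $2m$. The order of the torsion subgroup of $\Z^d/H$ divides every minor of size $\operatorname{rank} H$ in a matrix of generators of $H$. So this order is at most $d!\,(2m)^d \leq 2^k$.

\textbf{Conclusion.} Write $u = Q^k u'$. Since $Qu \in H$, the class of $u'$ in $\Z^d/H$ has finite order. This order is at most $2^k$, so no prime divides it more than $k$ times. The order of the class of $u$ is therefore coprime to $Q$. It also divides $Q$, so $u \in H$, a contradiction.
\end{proof}

We can now restrict whole orbits of variables in parallel.

\begin{lemma}
\label{lem:EliminateStrong}
If $X$ is reduced, then a domain $B$ with a strong family can be eliminated with period $N$.
\end{lemma}

\begin{proof}
For each layer $i$ with domain $B$, take $E_i$ from Lemma~\ref{lem:Recurrence}. For $\eta$ in this layer, let $C_\eta = \{x \in X \;|\; x_\eta \in E_i\}$. Say that two such variables $\eta, \eta'$ \emph{conflict} if $C_\eta \cap C_{\eta'} = \emptyset$. By Lemma~\ref{lem:Recurrence}, there is no conflict within an $N\Z^d$-orbit. Let $\Omega$ be a maximal union of such orbits containing no conflict. By (S2) and compactness, $X' = \bigcap_{\eta \in \Omega} C_\eta$ is nonempty.

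Let $\eta$ be in a layer $i$ with domain $B$. If $\eta \in \Omega$, then $X'_\eta \subset E_i$. Otherwise, by maximality and invariance, $\eta$ conflicts with a variable of $\Omega$, so $X'_\eta \cap E_i = \emptyset$. In both cases $X'_\eta \neq B$.
\end{proof}

In Lemmas~\ref{lem:EliminateAffine} and~\ref{lem:EliminateStrong}, the domain $B$ is understood to be maximal under inclusion among the domains of $X$, so that no other domain can shrink to $B$. This is the only case we use.

\section{Taylor shifts have short periods}

\begin{proof}[Proof of Theorem~\ref{thm:Periods}]
Let $\bA = (A;\omega)$, so that $X$ is an $\bA$-shift. We repeat the following round.

First, restrict each variable $\xi$ to $X^*_\xi$. The result is an $\bA$-shift with the same invariant measures, so it is reduced. If all its domains are singletons, stop. Otherwise, let $B$ be a domain of maximal cardinality. By Lemmas~\ref{lem:TwoCases}, \ref{lem:EliminateAffine} and~\ref{lem:EliminateStrong}, we can eliminate $B$ with a period polynomial in the current number of layers. Continue with the resulting grouping.

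The set of values of a variable can only shrink, and no domain properly contained $B$ when it was eliminated. So $B$ never reappears, and there are at most $2^q$ eliminations. If round $j$ starts with $n_j$ layers and uses period $N_j$, then $N_j$ is polynomial in $n_j$, and $n_{j+1} = n_jN_j^d$. Hence $\prod_j N_j$ is polynomial in $n$. The final subshift is a single fixed point, and it comes from a point of $X$ with period $\prod_j N_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Dichotomy}]
We may restrict $\Gamma$ to a smallest image of a unary polymorphism. This changes neither the satisfiability of instances nor the existence of a WNU polymorphism, and afterwards every unary polymorphism is an automorphism.

\textbf{The algorithm.} Let $\omega$ be a WNU polymorphism. After composing it with the inverse of the automorphism $x \mapsto \omega(x,\ldots,x)$, we may assume it is idempotent. Consider a satisfiable instance of size $s$. The $2s$-grouping of its solution set is one-step, is closed under $\omega$, and has at most $s(2s)^d$ layers. By Theorem~\ref{thm:Periods}, some solution has period polynomial in $s$.

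The solutions with period $N$ are the solutions of an instance of $\CSP(\Gamma)$ on the variables $(\Z/N\Z)^d \times I$. So it suffices to run the algorithm of \cite{Bu17,Zh20} on this finite instance for each $N$ up to the polynomial bound.

\textbf{Hardness.} Suppose $\Gamma$ has no WNU polymorphism. We follow the usual reduction \cite{BuJeKr05}, taking care to avoid global variables and equality constraints. By \cite{MaMc08}, in the form given in \cite[Section~4]{Zh21}, there are disjoint nonempty $B_0, B_1 \subset A$ such that
\[ R = (B_0 \cup B_1)^3 \setminus (B_0^3 \cup B_1^3) \]
is preserved by all idempotent polymorphisms. By the Galois correspondence \cite{Ge68}, $R$ is defined by an existentially quantified conjunction of relations of $\Gamma$ and equalities, with elements of $A$ allowed as constants. In $R$, no coordinate is constant and no two coordinates are always equal, so the equalities can be removed by substitution.

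Read $B_0$ as false and $B_1$ as true, and let $b \in B_0$. Then $R(x,y,y)$ expresses negation, and
\[ \exists t, t' : R(x,y,t) \wedge R(t,t',t') \wedge R(t',z,b) \]
expresses $x \vee y \vee z$. Using new layers for the quantified variables, we reduce periodic $3$-SAT to $\CSP_d(\Gamma)$ with constants.

To remove the constants, add a layer $\ell_a$ for each $a \in A$, and use $(0,\ell_a)$ in place of $a$. Add the constraints $R'((u_1,\ell_{a_1}), \ldots, (u_k,\ell_{a_k}))$ for all $R' \in \Gamma$, $(a_1,\ldots,a_k) \in R'$ and $u_1, \ldots, u_k \in W$. They are satisfied by $x_{v,\ell_a} = a$. In any solution, for every $v$ and every map $u : A \to W$, the map $a \mapsto x_{v+u(a),\ell_a}$ is a unary polymorphism, hence a bijection. Two bijections of $A$ that differ in at most one argument are equal. It follows that $x_{v,\ell_a} = \alpha(a)$ for a single automorphism $\alpha$, and applying $\alpha^{-1}$ gives a solution with the intended constants.

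Periodic $3$-SAT is PSPACE-hard for $d = 1$ \cite{Or85}, and $\Pi^0_1$-hard for $d \geq 2$ \cite{Be66,Fr98b}. The matching upper bounds come from searching for a cycle in a graph of exponential size, and from compactness. Applied to an aperiodic tile set, the reduction also gives a satisfiable instance with no periodic solution.
\end{proof}

\section{Questions}

We have bounded the size of the torus needed to find a solution. Our proof does not bound the size of the box needed to refute an instance.

\begin{question}
Let $\Gamma$ have a WNU polymorphism. Is every unsatisfiable instance of $\CSP_d(\Gamma)$ already unsatisfiable on a box of polynomial size?
\end{question}

The exponent given by our proof grows very quickly with $d$ and $|A|$, while Example~\ref{ex:Lower} only forces it to be at least $d$.

\begin{question}
What is the best exponent in Theorem~\ref{thm:Periods}?
\end{question}

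Periodic instances make sense on every finitely generated group, and the theory of avoshifts in \cite{Sa24} reaches polycyclic groups. The counting in Theorem~\ref{thm:Followers}, however, relies on boxes in $\Z^d$.

\begin{question}
On a finitely generated nilpotent group, is periodic constraint satisfaction in P for every language with a WNU polymorphism?
\end{question}

\end{document}
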